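\documentclass[a4paper,leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\step}[1]{\smallskip\noindent\underline{\it Step #1.}}

\begin{document}
\title{{\bf The hyperbolic branch of\\Bernoulli's free boundary problem}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Henrot and Onodera continued a given monotone hyperbolic solution of Bernoulli's interior problem for a short time. We study the whole branch. In every dimension, a punctured neighborhood of a non-degenerate harmonic center is foliated by hyperbolic solutions, as conjectured by Flucher and Rumpf. In a smooth convex planar domain we determine all solutions: above the critical constant there are exactly two, one elliptic and one hyperbolic. In every dimension $n\ge3$ we construct a convex domain in which the global foliation known for the ball does not exist.
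\end{abstract}

\section{Introduction}

Given a bounded domain $\Omega\subset\R^n$, $n\geq2$, we look for a non-empty open set $A\Subset\Omega$ and a constant $Q>0$ admitting a function $u$ with
\begin{equation}\label{bernoulli}
\left\{\begin{aligned}
\Delta u&=0&&\text{in }\Omega\setminus\overline A,\\
u&=0&&\text{on }\partial\Omega,\\
u=1,\quad\partial_\nu u&=Q&&\text{on }\partial A,
\end{aligned}\right.
\end{equation}
where the unit normal $\nu$ points into $A$. We call $A$ a \emph{solution} if $\partial A$ is of class $C^{2,\alpha}$ and \eqref{bernoulli} holds for some $Q$. Then $\partial A$ is analytic \cite{KN}. We always put $u=1$ in $A$. Roughly, a solution is elliptic if it grows with $Q$, and hyperbolic if it shrinks (Definition \ref{types}). A family $(A_t)$ of connected solutions, indexed by an open interval, \emph{foliates} a set $E$ if $\overline{A_s}\subset A_t$ for $s<t$ and $\bigcup_t\partial A_t=E$.

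\begin{example}
In the unit disk, the concentric disk of radius $r$ is a solution with $1/Q=r\log(1/r)$. Each $Q>e$ occurs twice: for a hyperbolic disk with $r<1/e$ and for an elliptic disk with $r>1/e$. These solutions foliate the punctured disk. Balls in $\R^n$ behave in the same way.
\end{example}

How much of this picture survives in a convex domain? The elliptic half does. By the work of Acker \cite{A}, Henrot and Shahgholian \cite{HS}, and Cardaliaguet and Tahraoui \cite{CT1}, there is a threshold $Q_*$, the solution at $Q_*$ is unique, and an increasing family of convex solutions joins it to $\Omega$. For the other half, Flucher and Rumpf \cite{FR} conjectured that hyperbolic solutions concentrate at non-degenerate harmonic centers. Henrot and Onodera \cite[Theorem 1.1]{HO} proved that a solution already known to be non-degenerate, hyperbolic and monotone can be continued a little in the direction of increasing $Q$. They recorded both the conjecture and the global foliation as open questions.

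\bigskip

Our first result proves the conjecture. Write the Green function of $\Omega$ as $G(x,y)=\Gamma(x-y)-h(x,y)$, where $\Gamma$ is the fundamental solution of $-\Delta$. Harmonic centers are the minimum points of the Robin function $R(x)=h(x,x)$.

\begin{theorem}\label{local}
Let $x_0\in\Omega$ be a non-degenerate critical point of $R$. There is an analytic family $(A_\varepsilon)_{0<\varepsilon<\varepsilon_0}$ of convex, non-degenerate, hyperbolic and monotone solutions which foliates a punctured neighborhood of $x_0$. It has the form
\[
\partial A_\varepsilon=\{a_\varepsilon+\varepsilon(1+\rho_\varepsilon(\omega))\omega\mid\omega\in\mathbb S^{n-1}\},
\]
with $a_\varepsilon=x_0+O(\varepsilon^2)$ and $\|\rho_\varepsilon\|_{C^{2,\alpha}}=O(\varepsilon^n)$, and $Q\uparrow\infty$ as $\varepsilon\downarrow0$. If $n\ge3$, every connected solution contained in a sufficiently small ball about $x_0$ belongs to this family.
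\end{theorem}

In the plane we describe the entire solution set.

\begin{theorem}\label{plane}
Let $\Omega\subset\R^2$ be bounded and convex.
\begin{enumerate}[(A)]
\item For each $P\in(0,|\partial\Omega|)$ there is exactly one connected solution $A(P)$ of perimeter $P$, and there are no other connected solutions. It is strictly convex and depends analytically on $P$. It tends to the harmonic center as $P\to0$ and to $\Omega$ as $P\to|\partial\Omega|$. If $\partial\Omega$ is smooth, every solution is connected.
\item Its constant $Q(P)$ tends to $\infty$ at both ends and has exactly one critical point $P_*$. Thus \eqref{bernoulli} has no, one or two connected solutions according as $Q$ is below, equal to or above $Q(P_*)$.
\item For $P<P_*$, $A(P)$ is non-degenerate and hyperbolic, with Morse index one. For $P>P_*$ it is non-degenerate, elliptic and monotone. The solution $A(P_*)$ is parabolic.
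\item If $\Omega$ is invariant under a non-trivial rotation (for instance, if it is centrally symmetric), then the hyperbolic solutions are monotone too, and $(A(P))$ foliates $\Omega$ minus its center.
\end{enumerate}
\end{theorem}

For general convex domains, the global foliation question has a negative answer.

\begin{theorem}\label{counter}
For every $n\geq3$ there is a bounded, strictly convex domain $\Omega\subset\R^n$ with analytic boundary such that, for no $x_0\in\Omega$, is $\Omega\setminus\{x_0\}$ foliated by solutions.
\end{theorem}

\begin{remark}
Two questions are left open. In a planar convex domain without rotational symmetry, we prove that the sets $A(P)$ are nested only for small $P$ and for $P$ above a value less than $P_*$. We also do not count the solutions when $n\geq3$.
\end{remark}

The proof of Theorem \ref{local} is a Lyapunov--Schmidt reduction, in the spirit of Ye's foliations by small spheres \cite{Y}. See \cite{CWW} for a related construction of hollow vortices in the whole plane. The main tool for Theorem \ref{plane} is an inequality for the second variation (Proposition \ref{key}), obtained by taking $\nabla u$ as the independent variable. Its model is the Gauss map argument of Meeks and White \cite{MW} for minimal annuli. The conformal parametrization of $\Omega\setminus\overline A$ was also used recently by Djit\'e and Seck \cite{DS} to estimate $Q_*$. Other borrowed ideas are credited where they occur.

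Section \ref{s-ift} sets up the linearization. Section \ref{s-red} treats small solutions and proves Theorem \ref{local}. Sections \ref{s-lin} and \ref{s-plane} are devoted to Theorem \ref{plane}, and Section \ref{s-counter} to Theorem \ref{counter}.

\section{Implicit function theorem}\label{s-ift}

We write $N$ for the outer normal of a set, so that $N=-\nu$ on $\partial A$. Let $H$ be the sum of the principal curvatures of $\partial A$, positive for balls; this sign is opposite to that of \cite{HO}. Since $u$ is harmonic,
\begin{equation}\label{normal}
\partial_\nu|\nabla u|=H|\nabla u|\quad\text{on }\partial A.
\end{equation}
We identify a function $f$ on $\partial A$ with its harmonic extension to $\Omega\setminus\overline A$ that vanishes on $\partial\Omega$, and put
\[
Lf:=\partial_\nu f-Hf.
\]

\begin{definition}[see \cite{FR,HO}]\label{types}
A solution is \emph{non-degenerate} if $\ker L=\{0\}$. It is \emph{elliptic} (\emph{hyperbolic}) if $Lp=1$ is solvable and all solutions $p$ have positive (negative) integral over $\partial A$; otherwise it is \emph{parabolic}. It is \emph{monotone} if $p$ has that sign everywhere on $\partial A$.
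\end{definition}

\begin{proposition}\label{ift}
For an embedding $\theta\in C^{2,\alpha}(\partial A,\R^n)$ near the identity, let $u_\theta$ be the capacitary potential in $\Omega$ of the set bounded by $\theta(\partial A)$. Then $F(\theta):=|\nabla u_\theta|\circ\theta$ is an analytic map into $C^{1,\alpha}(\partial A)$. If $A$ is a solution, then
\[
F'(\mathrm{id})\dot\theta=Q\,LV,\qquad V=\dot\theta\cdot N,
\]
and $L:C^{2,\alpha}\to C^{1,\alpha}$ is Fredholm of index zero.
\end{proposition}

\begin{proof}
Extend $\theta-\mathrm{id}$ by a bounded linear operator to a map supported in a collar of $\partial A$. The pull-back of $u_\theta$ solves a divergence form equation whose coefficients are analytic in $\theta$, with values in $C^{1,\alpha}$. By the Lax--Milgram lemma and Schauder theory, it depends analytically on $\theta$ in $H^1$, and in $C^{2,\alpha}$ near $\partial A$. The shape derivative of $u$ has boundary values $QV$, and \eqref{normal} gives the formula for $F'$; compare \cite[Section 3]{HO}. Finally, $L$ is a compact perturbation of the Dirichlet-to-Neumann isomorphism.
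\end{proof}

Thus no derivatives are lost if one linearizes at a solution. The following routine consequence is not needed later, but it removes the monotonicity, type and sign assumptions from \cite[Theorem 1.1]{HO}. Here $h^{k+\alpha}$ is the little H\"older space. For variable $Q$, non-degeneracy refers to $L+Q^{-1}\partial_\nu Q$.

\begin{corollary}
Let $Q(x,t)>0$ be of class $C^{3,\alpha}$, and let $A$ be a non-degenerate solution for $Q(\cdot,0)$. For small $t$ of either sign there is a locally unique solution for $Q(\cdot,t)$. As a normal graph over a smooth hypersurface near $\partial A$, it is continuous in $t$ with values in $h^{3+\alpha}$ and $C^1$ with values in $h^{2+\alpha}$.
\end{corollary}

\begin{proof}
The hodograph method \cite{KN} and Schauder estimates give $\partial A\in C^{4,\alpha}$. The map $F(\theta)-Q(\theta,t)$, restricted to normal graphs, is $C^1$ from $C^{2,\alpha}\times\R$ to $C^{1,\alpha}$. Its derivative $V\mapsto(L+Q^{-1}\partial_\nu Q)(QV)$ is invertible, so we obtain a $C^1$ curve of solutions in $C^{2,\alpha}$. The same estimates bound this curve locally in $C^{4,\alpha}$, and interpolation finishes the proof.
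\end{proof}

\section{Characterization by a finite-dimensional equation}\label{s-red}

The capacitary potential of $A$ equals $\int_{\partial A}G(\cdot,y)|\nabla u(y)|\,d\sigma$. By the jump relation for single layers, $A$ is therefore a solution if and only if
\[
v_A:=\int_{\partial A}G(\cdot,y)\,d\sigma(y)
\]
is constant on $\partial A$, and the constant is $1/Q$ (see \cite[Section 4]{HO}).

Let $X\subset C^{2,\alpha}(\mathbb S^{n-1})$ be the space of functions orthogonal to all affine functions. For small $\rho\in X$ put $\Sigma_\rho=\{(1+\rho(\omega))\omega\}$, and let $A(a,\varepsilon,\rho)$ be the set bounded by $a+\varepsilon\Sigma_\rho$.

\begin{proposition}\label{reduction}
For $a\in\Omega$ and small $|\varepsilon|$ there is $\rho(a,\varepsilon)\in X$, analytic in $(a,\varepsilon)$ and of size $O(\varepsilon^n)$, with the following property. If $\varepsilon>0$ and $\rho\in X$ are small, then $A(a,\varepsilon,\rho)$ is a solution if and only if $\rho=\rho(a,\varepsilon)$ and
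\[
\mathcal G(a,\varepsilon):=\frac1{|\Sigma|^2}\iint_{\Sigma\times\Sigma}(\nabla_xh)(a+\varepsilon x,a+\varepsilon y)\,d\sigma\,d\sigma=0,
\]
where $\Sigma=\Sigma_{\rho(a,\varepsilon)}$. Moreover, $\mathcal G(a,\varepsilon)=\frac12\nabla R(a)+O(\varepsilon^2)$.

If $n\ge3$, the required smallness depends only on a lower bound for $\operatorname{dist}(a,\partial\Omega)$, and $\Omega$ may be unbounded. Both $\rho(a,\varepsilon)$ and $\mathcal G$ depend continuously on $h$ under locally uniform convergence.
\end{proposition}

\begin{proof}
Up to an additive constant, $\varepsilon^{-1}v_A(a+\varepsilon x)$ equals
\begin{align*}
E(x):={}&\int_{\Sigma_\rho}\Gamma(x-y)\,d\sigma(y)\\
&-\varepsilon^{n-2}\int_{\Sigma_\rho}\bigl[h(a+\varepsilon x,a+\varepsilon y)-h(a,a+\varepsilon y)\bigr]d\sigma(y).
\end{align*}
A single layer potential, pulled back to the sphere, depends analytically on its support in $C^{2,\alpha}$ \cite{LR}. Hence $E|_{\Sigma_\rho}\in C^{2,\alpha}(\mathbb S^{n-1})$ is analytic in $(\rho,a,\varepsilon)$. We first solve
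\begin{equation}\label{aux}
E(x)=\beta+b\cdot x\quad\text{on }\Sigma_\rho
\end{equation}
for $(\rho,\beta,b)\in X\times\R\times\R^n$. At $\varepsilon=0$, the unit sphere solves \eqref{aux} with $b=0$. The derivative of $E|_{\Sigma_\rho}$ with respect to $\rho$ there is
\[
\int_{\mathbb S^{n-1}}\bigl[\nabla\Gamma(x-y)\cdot(\rho(x)x-\rho(y)y)+(n-1)\Gamma(x-y)\rho(y)\bigr]d\sigma(y)=-\frac\rho2+\frac n2\mathcal S\rho,
\]
where $\mathcal S$ is the single layer operator of the sphere. This operator is compact and acts on spherical harmonics of degree $k\geq1$ by $1/(2k+n-2)$. So the derivative has eigenvalues $(1-k)/(2k+n-2)$, $k\geq2$, on $X$, and is an isomorphism of $X$. The implicit function theorem now solves \eqref{aux} uniquely. For $\rho=0$, $E$ is affine on the sphere up to $O(\varepsilon^n)$, whence $\rho(a,\varepsilon)=O(\varepsilon^n)$.

Both sides of \eqref{aux} are harmonic inside $\Sigma$, so $\nabla E=b$ there. The interior limit of the gradient of the first term of $E$ is
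\[
\tfrac12N(x)+\text{p.v.}\int_\Sigma\nabla\Gamma(x-y)\,d\sigma(y).
\]
Its integral over $\Sigma$ vanishes, since $\nabla\Gamma$ is odd. Hence $b=-\varepsilon^{n-1}|\Sigma|\,\mathcal G$, which proves the characterization. The expansion of $\mathcal G$ follows from $\nabla R(a)=2\nabla_xh(a,a)$ and $\int_\Sigma x\,d\sigma=O(\varepsilon^n)$.

For the last assertions, note that the domain enters only through $h$, which is harmonic in each variable. For $n\ge3$ it satisfies $0\le h(x,y)\le\Gamma(\operatorname{dist}(y,\partial\Omega))$.
\end{proof}

The next lemma shows that no small connected solutions are missed. Its proof combines a $P$-function, as in \cite{PP}, with the Heintze--Karcher argument of \cite{MR}.

\begin{lemma}\label{round}
Let $n\ge3$ and $d>0$. Let $A_j$ be connected solutions in domains $\Omega_j\supset B_d(0)$, with $A_j\subset B_{r_j}(0)$ and $r_j\to0$. Then, for large $j$, $A_j=A(a_j,\varepsilon_j,\rho_j)$ with $a_j\to0$, $\varepsilon_j\to0$ and $\rho_j\to0$ in $X$.
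\end{lemma}

\begin{proof}
We drop the index $j$. The capacity $m=Q|\partial A|$ tends to $0$. Since $u=Qv_A$, we have $u+|\nabla u|\le Cm$ on $\partial B_{d/2}$. Comparison with the smallest ball about $0$ containing $A$ gives $Q\geq(n-2)/r_j\to\infty$.

Put $\tau=\frac{n-2}{n-1}$. The function $|\nabla u|^\tau$ is subharmonic \cite{SW}, and hence so is
\[
|\nabla u|^\tau-Q^\tau\frac{u+m^\tau}{1+m^\tau}.
\]
The latter vanishes on $\partial A$ and is negative on $\partial B_{d/2}$, so it is non-positive in between. Thus $|\nabla u|\le Q$ in $B_{d/2}$, and \eqref{normal} gives $H\ge(1-o(1))Q/\tau$. The Rellich--Pohozaev identity in $B_{d/2}\setminus A$ reads $nQ^2|A|=(n-2)m+O(m^2)$. After a dilation making $Q=n-2$, we therefore have
\[
H\ge(n-1)(1-o(1)),\qquad n|A|=(1+o(1))|\partial A|.
\]
Let $r$ be the inradius of $A$. Parametrizing $A$ by shortest segments to $\partial A$ and using the arithmetic-geometric mean inequality, we get
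\[
|A|\le\int_{\partial A}\int_0^r\Bigl(1-\frac{tH}{n-1}\Bigr)_+^{n-1}dt\,d\sigma .
\]
Consequently $\liminf r\ge1$.

Center an inscribed ball $B_r$ at the origin, and let $z\in\partial B_r\cap\partial A$. The dilated domain contains a ball $B_D$ with $D/r\to\infty$. Let $v$ be the capacitary potential of $B_r$ in $B_D$. Then $u\geq v$, so
\[
n-2\le|\nabla v(z)|=(1+o(1))(n-2)/r.
\]
Thus $r\to1$. The function $u-v\ge0$ is superharmonic in $B_D\setminus\overline{B_r}$ and vanishes at $z$, where its normal derivative is $o(1)$. The weak Harnack inequality and Hopf's barrier give $u-v\to0$ in $L^1_{\rm loc}(\{|x|>1\})$. By the gradient bound, $u\to\min(1,|x|^{2-n})$ locally uniformly. Since $A$ is connected, $B_{1-o(1)}\subset A\subset B_{1+o(1)}$.

At a fixed small scale, $(1-u)/(n-2)$ is thus trapped between two close half-space solutions near every point of $\partial A$. By \cite[Theorem 1.1]{D}, such flat free boundaries are $C^{1,\alpha}$ graphs with uniform bounds. Higher derivatives are then bounded by \cite{KN}. So $\partial A$ converges smoothly to the unit sphere. A small change of center and radius achieves $\rho\in X$.
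\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Since $D^2R(x_0)$ is invertible, $\mathcal G(a,\varepsilon)=0$ has a locally unique analytic solution $a_\varepsilon=x_0+O(\varepsilon^2)$. Put $\rho_\varepsilon=\rho(a_\varepsilon,\varepsilon)$. The corresponding solutions $A_\varepsilon$ are convex. Their outward normal velocity with respect to $\varepsilon$ is $V=1+O(\varepsilon)>0$, so they foliate a punctured neighborhood of $x_0$. Evaluating $v_A$ gives
\[
\frac1Q=\begin{cases}\varepsilon/(n-2)+\varepsilon^2f_1(\varepsilon)&(n\ge3),\\ \varepsilon(1+\varepsilon f_1(\varepsilon))\log(1/\varepsilon)+\varepsilon f_2(\varepsilon)&(n=2),\end{cases}
\]
with $f_1,f_2$ analytic at $0$. Hence $Q'(\varepsilon)<0$, and $p=QV/Q'(\varepsilon)$ is a negative solution of $Lp=1$.

To prove non-degeneracy, let $LV_0=0$. Every function in $C^{2,\alpha}(\partial A_\varepsilon)$ is the normal velocity of a variation $(\dot a,\dot\varepsilon,\dot\rho)$, because $X$ and the affine functions span $C^{2,\alpha}(\mathbb S^{n-1})$ and $\rho_\varepsilon$ is small. Let $A^s$ be the affine path in these parameters with velocity $V_0$. By Proposition \ref{ift}, $|\nabla u|=Q+O(s^2)$ on $\partial A^s$. Hence $v_{A^s}=1/Q+O(s^2)$ there. So the variation solves the linearizations of \eqref{aux} and of $b=0$, and must be $\dot\varepsilon$ times the tangent of our family. It leaves $Q$ unchanged, so $\dot\varepsilon=0$ and $V_0=0$.

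The uniqueness statement follows from Lemma \ref{round} and Proposition \ref{reduction}.
\end{proof}

\section{Linearized problem in the plane}\label{s-lin}

In this section and the next, $\Omega\subset\R^2=\mathbb C$ is bounded and convex. For a solution $A$ we write $\kappa=H$, $c=1/Q$ and $U=c(1-u)$. Thus $U=0$ and $|\nabla U|=1$ on $\partial A$, and $U=c$ on $\partial\Omega$.

\begin{lemma}\label{convex}
Every solution satisfies $|\nabla U|<1$ in $\Omega\setminus\overline A$, and its components are convex with $\kappa>0$. If $\partial\Omega$ is smooth, then $A$ is connected.
\end{lemma}

\begin{proof}
The set $\Omega\setminus\overline A$ is connected, since $u$ would be constant in any component not adjacent to $\partial\Omega$. Exhaust $\Omega$ by smooth convex domains $\Omega_j$, and let $u_j$ be the capacitary potential of $A$ in $\Omega_j$. The subharmonic function $|\nabla u_j|$ has non-positive outer normal derivative on $\partial\Omega_j$. By Hopf's lemma it attains its maximum on $\partial A$. In the limit $|\nabla u|\le Q$. As $u$ is not affine, the inequality is strict inside, and Hopf's lemma with \eqref{normal} gives $\kappa>0$.

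For connectedness we use the correspondence with minimal surfaces due to Traizet \cite{T}. Put $v=U_x+iU_y$, which is antiholomorphic. Consider the form equal to $dz-v^2d\bar z$ in $\Omega\setminus\overline A$ and to $2\,dz$ in $A$. Both expressions are closed, and they agree along $\partial A$. So the form is $dZ$ for a Lipschitz map $Z:\overline\Omega\to\mathbb C$. Outside $\overline A$, $DZ$ is symmetric, with eigenvalue $1+|v|^2$ along the level lines of $U$ and $1-|v|^2>0$ across them. Hence $Z$ is injective, and $Z(\partial\Omega)$ is a smooth convex curve.

The map $(Z,2U)$ is harmonic and conformal on $\Omega\setminus\overline A$, with conformal factor $1+|v|^2$. Its image meets the horizontal plane orthogonally along $Z(\partial A)$. Reflection produces a compact, connected, embedded minimal surface bounded by $Z(\partial\Omega)\times\{\pm2c\}$. Its genus is $k-1$, where $k$ is the number of components of $A$. A theorem of Ros \cite{R} states that a compact connected minimal surface bounded by two convex curves in horizontal planes, one a vertical translate of the other, is an annulus. Thus $k=1$.
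\end{proof}

From now on $A$ is a connected solution of perimeter $P$. The level curves of $U$ are convex and $\nabla U\ne0$ \cite{Le}. Together with its conjugate, $U$ defines a conformal coordinate $W=t+i\phi$, $t=U$, which identifies $\Omega\setminus A$ with the cylinder $[0,c)\times\R/P\mathbb Z$. The inverse map satisfies
\[
z'(W)=e^{w},\qquad w=-\log|\nabla U|+i\vartheta,\qquad w(W+iP)=w(W)+2\pi i,
\]
where $\vartheta$ is the argument of $\nabla U$. By convexity, the harmonic function $\operatorname{Re}w'=\partial_\phi\vartheta$ is non-negative. It equals $\kappa$ on $t=0$. Therefore
\begin{equation}\label{rew}
\operatorname{Re}w'>0\qquad(0\le t<c).
\end{equation}

We shall twice use the following fact.

\smallskip\noindent$(\star)$ \emph{If $\xi(x)=\alpha x-b\not\equiv0$, with $\alpha\in\R$ and $b\in\R^2$, then the bounded harmonic function $\xi\cdot\nabla U$ does not have zero boundary values on $\partial\Omega$.}

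\smallskip\noindent
Otherwise $|\xi\cdot\nabla u|\le Cu$ by the maximum principle. Some trajectory of $\xi$ or $-\xi$ reaches $\partial\Omega$ from inside in finite time, and Gronwall's lemma would keep $u$ away from zero along it.

Let $\mathcal H$ be the space of $\psi\in H^1(\Omega\setminus\overline A)$ vanishing on $\partial\Omega$, and put
\[
\B(\psi,\chi)=\int_{\Omega\setminus A}\nabla\psi\cdot\nabla\chi\,dx-\int_{\partial A}\kappa\psi\chi\,d\sigma,\qquad\B(\psi)=\B(\psi,\psi).
\]
For harmonic $f\in\mathcal H$ we have $\B(f,\psi)=\int_{\partial A}(Lf)\psi\,d\sigma$. The Morse index of $A$ is the index of $\B$.

\begin{proposition}\label{key}
Every non-zero $\psi\in\mathcal H$ satisfies
\begin{equation}\label{ineq}
\B(\psi)>-\frac1{2\pi}\Bigl(\int_{\partial A}\kappa\psi\,d\sigma\Bigr)^2 .
\end{equation}
In particular, there is no two-dimensional subspace of $\mathcal H$ on which $\B\le0$.
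\end{proposition}

\begin{proof}
The strip $0\le t<c$ is convex, so \eqref{rew} implies that $w$ is injective on it. Hence $e^{-w}=U_x-iU_y$ maps $\Omega\setminus A$ conformally and injectively into the closed unit disk. It takes $\partial A$ onto the unit circle, with $d\vartheta=\kappa\,d\sigma$.

Transplant $\psi$ by this map and extend it by zero. Approximation by functions vanishing near $\partial\Omega$ shows that the result $\tilde\psi$ lies in $H^1$ of the disk and has the same Dirichlet integral. If $\psi_k$ are its Fourier coefficients on the circle, Dirichlet's principle gives
\[
\B(\psi)\ge2\pi\sum_{k\in\mathbb Z}(|k|-1)|\psi_k|^2\ge-2\pi\psi_0^2,\qquad2\pi\psi_0=\int_{\partial A}\kappa\psi\,d\sigma .
\]
Equality forces $\tilde\psi$ to be affine, that is, $\psi=\beta+b\cdot\nabla U$. Then $\psi$ is harmonic and tends to zero uniformly at $\partial\Omega$. Every level curve of $U$ contains a point where $b\cdot\nabla U=0$, so $\beta=0$. By $(\star)$, $b=0$.
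\end{proof}

\begin{corollary}\label{signs}
There is a unique pair $(V,\gamma)\in C^{2,\alpha}(\partial A)\times\R$ with
\[
LV=\gamma,\qquad\int_{\partial A}\kappa V\,d\sigma=1,
\]
and the operator $(V,\gamma)\mapsto(LV-\gamma,\int\kappa V)$ is an isomorphism. If $\gamma\ne0$, then $A$ is non-degenerate. If $\gamma\ge0$, then $V>0$. If $\gamma<0$, then $\B$ has index one.
\end{corollary}

\begin{proof}
Suppose that $LV=\gamma$ and $\int\kappa V=m$. Put $\beta=\gamma/Q$ and $q=V-\beta$ on $\partial A$. Since $L1=Q-\kappa$ and $\int\kappa=2\pi$,
\[
Lq=\beta\kappa,\qquad\int_{\partial A}\kappa q\,d\sigma=m-2\pi\beta,\qquad\B(q)=\beta(m-2\pi\beta).
\]
If $q=0$, then $\beta=0$ and $V=0$. If $q\neq0$, then \eqref{ineq} reads $m(m-2\pi\beta)>0$. Taking $m=0$, we see that the operator is injective. It has index zero, so it is an isomorphism.

Now take $m=1$. Then $1-2\pi\beta>0$, and $\B(q)$ has the sign of $\gamma$. Moreover, $\mathcal H$ is the $\B$-orthogonal sum of $\R q$ and $\{\int\kappa\psi=0\}$, and $\B$ is positive definite on the second summand. This proves the assertions on non-degeneracy and index.

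If $\gamma>0$, then $\B$ is positive definite, and testing with the negative part of $V$ gives $V\ge0$. If $\gamma=0$, the positive and negative parts of $V$ are $\B$-orthogonal null vectors. One of them vanishes by Proposition \ref{key}, so again $V\ge0$. In both cases Hopf's lemma gives $V>0$.
\end{proof}

\section{The solution curve in the plane}\label{s-plane}

Let $\mathcal M$ be the set of connected solutions, with the topology of $C^{2,\alpha}$ convergence of the boundaries.

\begin{lemma}\label{cover}
The perimeter is a covering map from $\mathcal M$ onto $(0,|\partial\Omega|)$. Each sheet is an analytic curve $P\mapsto A(P)$. Its normal velocity is the function $V$ of Corollary \ref{signs}, and $\gamma=Q'(P)/Q(P)$.
\end{lemma}

\begin{proof}
\step1 The set $\mathcal M$ is not empty. Let $x_0$ minimize $R$, that is, maximize the conformal radius. A Riemann map centered at $x_0$ has the form $f(\zeta)=x_0+r(\zeta+a_3\zeta^3+\cdots)$, and the conformal radius at $f(\zeta)$ is
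\[
r\bigl(1-|\zeta|^2+3\operatorname{Re}(a_3\zeta^2)+O(|\zeta|^3)\bigr).
\]
By convexity, $1+\zeta f''/f'=1+6a_3\zeta^2+\cdots$ has positive real part. The Schwarz lemma gives $|a_3|\le1/3$, with equality only for a strip. This is the classical proof that $x_0$ is non-degenerate, and Theorem \ref{local} applies.

\step2 The first variation of the perimeter is $\int\kappa V$. By Proposition \ref{ift}, Corollary \ref{signs} and the analytic implicit function theorem, $P$ is a local coordinate on $\mathcal M$, with the stated velocity. It remains to show that $P$ is a proper map.

\step3 Fix a disk $B_\delta(x_1)\Subset\Omega$. For $t$ near $c$, the convex curve $\{U=t\}$ encloses this disk and has length at most $|\partial\Omega|$. Conservation of flux and the Rellich--Pohozaev identity give
\[
\int_{\{U=t\}}|\nabla U|\,d\sigma=P,\qquad\int_{\{U=t\}}|\nabla U|^2(x-x_1)\cdot N\,d\sigma=2|A|.
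\]
By the Cauchy--Schwarz inequality, $\delta P^2\le2|\partial\Omega||A|$.

Let $A_j\in\mathcal M$ have perimeters $P_j\to P\in(0,|\partial\Omega|)$. A subsequence converges in the Hausdorff metric to a convex set $K$. It has interior points by the last inequality, and $K\neq\overline\Omega$. So there is $x\in\partial K\cap\Omega$. For a cut-off function $0\le\chi\in C_c^\infty(\Omega)$ equal to $1$ near $x$,
\[
Q_j\int_{\partial A_j}\chi\,d\sigma=-\int_\Omega u_j\Delta\chi\,dx\le C .
\]
Hence $Q_j$ is bounded. Since $c_j\le\operatorname{dist}(A_j,\partial\Omega)$, the numbers $c_j$ stay in a compact subset of $(0,\infty)$, and $K\subset\Omega$.

As $\operatorname{Re}w=0$ on $t=0$, reflection extends $\operatorname{Re}w'$ to a positive harmonic function on $|t|<c_j$. On $t=0$ it equals $\kappa$ and has mean $2\pi/P_j$. Harnack's inequality therefore bounds $\kappa$ and all its arclength derivatives. So a subsequence of $\partial A_j$ converges smoothly, and the limit is a solution.
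\end{proof}

\begin{lemma}\label{fold}
On each sheet, every critical point of $c(P)$ is a strict local maximum.
\end{lemma}

\begin{proof}
As $P\to|\partial\Omega|$, we have $A(P)\to\Omega$ and thus $c\to0$. So $c$ is not constant, and near a critical point $P_0$,
\[
c(P_0+\tau)=c(P_0)+a\tau^k(1+o(1)),\qquad a\ne0,\ k\geq2.
\]
Put $P_1=P_0+\tau$ and $K=\frac12(A(P_0)+A(P_1))$. Near $P_0$ the support function of $A(P)$ is $C^2$ in $P$, and its derivative is $V>0$ by Corollary \ref{signs}. Hence the smallest nearby leaf $A(P_2)$ containing $K$ has $P_2=P_0+\tau/2+O(\tau^2)$.

We use Borell's inequality \cite{B}, as in \cite{CT1}: if $u_0,u_1,u_K$ are the capacitary potentials in the convex domain $\Omega$ of two convex sets and of their Minkowski mean, then
\[
u_K\bigl(\tfrac12(y_0+y_1)\bigr)\ge\min\{u_0(y_0),u_1(y_1)\}.
\]
Let $x=\frac12(x_0+x_1)$, with $x_i\in\partial A(P_i)$, be a point where $\partial K$ touches $\partial A(P_2)$, and let $N$ be the common normal. Write $c_i=c(P_i)$. Lemma \ref{convex} gives $u_i(x_i+sc_iN)\ge1-s$ for small $s>0$. The potential $u_2$ of $A(P_2)$ dominates $u_K$, so
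\[
u_2\bigl(x+\tfrac s2(c_0+c_1)N\bigr)\ge1-s.
\]
Letting $s\to0$ yields $c_2\ge\frac12(c_0+c_1)$, that is, $a\tau^k(2^{-k}-\frac12+o(1))\ge0$. Thus $a\tau^k<0$ for both signs of $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
\step1 \emph{There is only one sheet.} By Lemma \ref{fold}, $c$ has at most one critical point on each sheet. So near $P=|\partial\Omega|$ we have $Q'>0$ and $Q\to\infty$. There $V>0$, and the leaves increase to $\Omega$.

Parametrize the upper ends of two sheets as $A^1_Q$ and $A^2_Q$. For large $Q$, let $A^2_{\tilde Q}$ be the smallest leaf containing $A^1_Q$. Comparing the potentials at a contact point gives $\tilde Q\le Q$. Hence $A^1_Q\subset A^2_Q$. By symmetry the two sets are equal, and the sheets coincide.

The family of Theorem \ref{local} is therefore the lower end of the unique sheet. In particular $Q\to\infty$ as $P\to0$. With Lemmas \ref{convex} and \ref{fold}, this proves (A) and (B).

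For $P\ne P_*$, the solution of $Lp=1$ is $p=V/\gamma$. At $P_*$ the kernel of $L$ contains $V>0$, so $Lp=1$ is not solvable. By Corollary \ref{signs}, (C) is proved once we know that $\int_{\partial A}V\,d\sigma>0$ for $P<P_*$.

\step2 \emph{Sign changes of the flux.} Let $P<P_*$, so that $\gamma<0$. The restriction $\psi$ of $V$ to a component of $\{V>0\}\subset\Omega\setminus\overline A$ satisfies $\B(\psi)=\gamma\int_{\partial A}\psi\le0$. By Proposition \ref{key}, there is only one component.

On the cylinder, $V$ extends by odd reflection across $t=c$. So $g(\phi):=-\partial_tV(c,\phi)$ is analytic and not identically zero. We claim that $g$ changes sign at most twice. If not, it has signs $+,-,+,-$ at four cyclically ordered points. Join the two positive points by a simple arc in $\{V>0\}$. This arc and one of the two arcs of $\{t=c\}$ between its ends bound a disk in the cylinder. The maximum principle gives $V\ge0$ in this disk, contradicting the negative sign on that arc.

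Hence there are $\phi_1\le\phi_2\le\phi_1+P$ such that $g\ge0$ on $[\phi_1,\phi_2]$ and $g\le0$ on $[\phi_2,\phi_1+P]$.

\step3 \emph{Hyperbolicity.} We adapt the supporting line argument of Lin \cite{Li}. The function $J=(\alpha x-b)\cdot\nabla U$ is bounded and harmonic. On $\partial A$ it satisfies $J=(\alpha x-b)\cdot N$ and $\partial_\nu J-\kappa J=-\alpha$. Green's formula on the cylinder gives
\begin{equation}\label{green}
\int_0^PJ(c,\phi)g(\phi)\,d\phi=\int_{\partial A}(\gamma J+\alpha V)\,d\sigma=\alpha\Bigl(2\gamma|A|+\int_{\partial A}V\,d\sigma\Bigr).
\end{equation}
Here boundary values at $t=c$ exist almost everywhere. Since the level curves are convex and tend to $\partial\Omega$, these values are
\[
J(c,\phi)=|\nabla U|\,j(\vartheta(c,\phi)),\qquad j(\vartheta):=\alpha s_\Omega(\vartheta)-b\cdot(\cos\vartheta,\sin\vartheta),
\]
where $s_\Omega$ is the support function of $\Omega$ and $\vartheta(c,\cdot)$ is non-decreasing.

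Put $\vartheta_i=\vartheta(c,\phi_i)$. We can choose $(\alpha,b)\ne0$ with $j\ge0$ on $[\vartheta_1,\vartheta_2]$ and $j\le0$ on $[\vartheta_2,\vartheta_1+2\pi]$. If $\vartheta_2-\vartheta_1=\pi$, take $\alpha=0$ and a suitable $b$. Otherwise take $\pm(1,y)$, where $y$ lies on both supporting lines with normals $\vartheta_1,\vartheta_2$ (and on $\partial\Omega$ if these lines coincide). Indeed, $s_\Omega-y\cdot(\cos\vartheta,\sin\vartheta)$ is non-positive on the shorter arc and non-negative on the longer one.

Now $Jg\ge0$, and by $(\star)$ the left side of \eqref{green} is positive. Hence $2\gamma|A|+\int V\neq0$ for all $P<P_*$. This quantity is continuous in $P$ and positive at $P_*$. Therefore $\int V>-2\gamma|A|>0$, which completes (C).

\step4 \emph{Symmetric domains.} We may assume that $\Omega$ is invariant under the rotation by $2\pi/k$ about $0$, for some $k\ge2$. By uniqueness, $A(P)$ and $V$ are invariant as well. Let $P<P_*$, and consider the harmonic function
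\[
Y=V+\gamma U .
\]
It satisfies $Y=V$ and $\partial_\nu Y=\kappa Y$ on $\partial A$, and $Y=\gamma c<0$ on $\partial\Omega$. Its restriction to any nodal domain that stays away from $\partial\Omega$ is a null vector of $\B$. By Proposition \ref{key}, there is at most one such domain. Since $\int\kappa V=1$, that domain is the whole set $\{Y>0\}$.

This set is thus connected and invariant. Join one of its points to the rotated point by a path in the set. The $k$ rotated copies of the path form a closed curve whose winding number about $A$ is $1$ modulo $k$. This curve separates $A$ from $\partial\Omega$. Every negative nodal domain reaches $\partial\Omega$, so $Y\ge0$ near $\partial A$. Hopf's lemma and $\partial_\nu Y=\kappa Y$ give $V>0$.

So the support function of $A(P)$ is strictly increasing on the whole interval $(0,|\partial\Omega|)$, and (D) follows.
\end{proof}

\section{Non-existence of foliated solutions}\label{s-counter}

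Let $n\geq3$ and $x=(x',x_n)$. Our domain is a perturbation of the slab $S=\{|x_n|<1\}$. The horizontal position of a small solution in it is fixed by a balance of forces on the walls. This balance depends slightly on the size of the solution, and a nearly degenerate choice of walls amplifies the dependence.

\begin{proof}[Proof of Theorem \ref{counter}]
\step1 \emph{Small solutions in the slab.} By the method of images, the regular part of the Green function $G_0$ of $S$ is
\[
h_0(x,y)=\sum_{j\ne0}(-1)^{j+1}\Gamma\bigl(x-(y',2j+(-1)^jy_n)\bigr).
\]
It follows that the Robin function depends only on $x_n$ and has positive second derivative. It also follows that
\[
h_0(x,0)=h_0(0,0)+q_1|x'|^2+q_nx_n^2+O(|x|^4),\qquad q_n=-(n-1)q_1>0 .
\]
Apply Proposition \ref{reduction} in $S$. By uniqueness, $A^\varepsilon:=A(0,\varepsilon,\rho(0,\varepsilon))$ has all the symmetries of $S$ that fix $0$. So $\mathcal G(0,\varepsilon)=0$, and $A^\varepsilon$ is a solution. The last component of $\mathcal G$ is strictly increasing in $a_n$ near $0$. Hence every solution $A(a,\varepsilon,\rho)$ in $S$ with $a_n,\varepsilon,\rho$ small is a horizontal translate of $A^\varepsilon$. The diameter of $A^\varepsilon$ is strictly increasing for small $\varepsilon$.

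Let $v^\varepsilon$ be the potential of $A^\varepsilon$, and $v^0=G_0(\cdot,0)$. Let $k_\varepsilon$ be the probability density on $\R^{n-1}$ proportional to $|\nabla v^\varepsilon(\cdot,1)|^2$. It is radial and decays exponentially.

We claim that $k_\varepsilon\ne k_0$ for small $\varepsilon>0$. Otherwise $v^\varepsilon$ is a multiple of $v^0$ outside $A^\varepsilon$, by uniqueness for the Cauchy problem. Then both $v^0$ and $|\nabla v^0|$ are constant on $\partial A^\varepsilon$. Consider its points $r_1e_1$ and $r_ne_n$, where $r_1,r_n=\varepsilon(1+o(1))$. Equality of the values of $v^0$ gives
\[
\Gamma'(\varepsilon)(r_1-r_n)=(q_1-q_n)\varepsilon^2(1+o(1)).
\]
At these points $|\nabla v^0|=-\Gamma'(r_i)+2q_ir_i+O(\varepsilon^3)$. Since $-\Gamma''(\varepsilon)/\Gamma'(\varepsilon)=(n-1)/\varepsilon$, the two values differ by $(n+1)(q_1-q_n)\varepsilon(1+o(1))\neq0$. This proves the claim.

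\step2 \emph{The domain.} By Lemma \ref{round}, there is $r_0=r_0(n)>0$ with the following property. If a domain contains $B_{1/2}(x)$, then each of its connected solutions contained in $B_{r_0}(x)$ has the form $A(a,\varepsilon,\rho(a,\varepsilon))$, with $|a-x|$, $\varepsilon$ and $\rho$ as small as required in Step 1.

Fix $\varepsilon>0$ with $k_\varepsilon\ne k_0$ and $D:=\operatorname{diam}A^\varepsilon<r_0$. A radial density is determined by its first marginal. So we can choose $\lambda>0$ and $t_0,C_0\in\R$ such that $\chi(t)=\tanh(\lambda(t-t_0))-C_0$ satisfies
\[
\int\chi(\zeta_1)k_0(\zeta)\,d\zeta=0,\qquad\mu:=\int\chi(\zeta_1)k_\varepsilon(\zeta)\,d\zeta\ne0 .
\]
The function $\chi$ is strictly increasing and changes sign. Let $\Phi\ge0$ be a primitive of $\chi$, fix $0<\eta<|\mu|/\lambda$, and define
\[
\varphi(\zeta)=\Phi(\zeta_1)+(\zeta_1-\eta\zeta_2)^2+\sum_{i=3}^{n-1}\zeta_i^2,\qquad
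\Omega_\delta=\{x_n^2+2\delta\varphi(x')<1\}.
\]
Then $\varphi$ is analytic and coercive, and $D^2\varphi>0$. For small $\delta>0$, $\Omega_\delta$ is bounded and strictly convex, with analytic boundary. It increases to $S$ as $\delta\downarrow0$, so its Green function $G_\delta$ increases to $G_0$.

\step3 \emph{The force on the walls.} Let $m_\delta\rightharpoonup m$ be probability measures supported in a fixed compact subset of $S$. Put $v_\delta=\int G_\delta(\cdot,y)\,dm_\delta$ and $v=\int G_0(\cdot,y)\,dm$. If $N'$ denotes the horizontal part of $N$, then
\begin{equation}\label{force}
\frac1\delta\int_{\partial\Omega_\delta}|\nabla v_\delta|^2N'\,d\sigma\longrightarrow\int_{\partial S}|\nabla v|^2\,\nabla\varphi(x')\,d\sigma .
\end{equation}
Indeed, $N'/\delta=\nabla\varphi/|(\delta\nabla\varphi,x_n)|$. Away from the supports, $0\le v_\delta\le Ce^{-|x'|}$, because $G_\delta\le G_0$. A half-space barrier then gives $|\nabla v_\delta|\le Ce^{-|x'|}$ on the convex boundary $\partial\Omega_\delta$.

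The part $|x'|>\delta^{-1/4}$ of the integral tends to zero, since $|\partial\Omega_\delta|$ grows only polynomially in $1/\delta$. On the remaining part $|x_n|\ge1/2$. There the walls converge locally smoothly, and $\nabla v_\delta$ converges locally uniformly up to them by Schauder estimates. Dominated convergence proves \eqref{force}.

The Robin function of $\Omega_\delta$ satisfies Hadamard's formula
\[
\nabla R_\delta(x)=\int_{\partial\Omega_\delta}|\nabla G_\delta(\cdot,x)|^2N\,d\sigma.
\]
By \eqref{force}, $\delta^{-1}\nabla_{x'}R_\delta(\cdot,0)$ converges locally uniformly to a positive multiple of $\nabla(\varphi*k_0)$. The function $\varphi*k_0$ is strictly convex and, by the choice of $\chi$, has its minimum at $0$. Using the symmetry in $x_n$, we find a critical point $x_\delta\to0$ of $R_\delta$. It is the only one, because the harmonic radius $R_\delta^{-1/(n-2)}$ of a bounded convex domain is strictly concave \cite{CT2}.

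\step4 \emph{Conclusion.} Suppose that, along a sequence $\delta\to0$, solutions $(A_t)$ foliate $\Omega_\delta\setminus\{x_0\}$. Every point other than $x_0$ lies on a leaf. Therefore
\[
\bigcap_t\overline{A_t}=\{x_0\},\qquad\bigcap_{s>t}\overline{A_s}=\overline{A_t},\qquad\bigcup_{s<t}A_s=A_t .
\]
So the leaves shrink to $x_0$, and their diameter varies continuously. Lemma \ref{round} and Proposition \ref{reduction} give $\nabla R_\delta(x_0)=0$, that is, $x_0=x_\delta$.

Choose a leaf of diameter $D$. It contains $x_\delta$, so it has the form described in Step 2. By the continuity in Proposition \ref{reduction}, a subsequence of these leaves converges in $C^{2,\alpha}$ to a solution in $S$ of diameter $D$. By Step 1, the limit is $(a',0)+A^\varepsilon$, with $|a'|\le1$.

For every solution, the Rellich identity for translations gives
\[
\int_{\partial\Omega_\delta}|\nabla u|^2N\,d\sigma=Q^2\int_{\partial A}N\,d\sigma=0.
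\]
Apply \eqref{force} to the normalized surface measures of the chosen leaves. We obtain
\[
\int\nabla\varphi(a'+\zeta)\,k_\varepsilon(\zeta)\,d\zeta=0 .
\]
Since $k_\varepsilon$ has mean zero, the second component says that $a_1=\eta a_2$. Hence $|a_1|\le\eta$. The first component then says that $\int\chi(a_1+\zeta_1)k_\varepsilon\,d\zeta=0$. As $\chi$ is $\lambda$-Lipschitz, $|\mu|\le\lambda\eta$, contrary to the choice of $\eta$. Thus $\Omega_\delta$ has the required property for all small $\delta>0$.
\end{proof}

\end{document}
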